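\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The constant phase angle law for the impedance of fractal electrodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the impedance $Z(s)$ of a fractal electrode, modeled by the Laplace equation with a Robin condition of large complex coefficient $s$. Halsey and Leibig predicted in 1992 that $Z(s)$ approaches its limit $Z_\infty$ like a constant phase element $Ks^{-\beta}$, where $\beta$ is determined by the dimension of the electrode and the correlation dimension of its harmonic measure. We prove this law for uniform domains with conformally self-similar boundary, in every space dimension. The amplitude $K$ is constant when the scaling ratios are incommensurable, and log-periodic otherwise. For the von Koch snowflake, the phase eventually stays within a tenth of a degree of the predicted value. We also obtain the exponent for planar curves that need not bound uniform domains, and we compute it for $\mathrm{SLE}_\kappa$ loops with $\kappa<4$. For the scaling limit of the external perimeter of a critical percolation cluster, this confirms Duplantier's prediction $\beta=11/16$.
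\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent An electrode at which no reaction takes place should respond to an alternating voltage like a capacitor in series with a resistor. Solid electrodes often behave otherwise. Over a wide range of frequencies $\omega$, their impedance is well fitted by
\begin{equation}\label{eq.cpa}
Z_\infty+K(i\omega)^{-\beta},\qquad K>0,\quad 0<\beta<1,
\end{equation}
see e.g. \cite{Brug}. The last term is called a constant phase element, because its argument $-\beta\pi/2$ does not depend on $\omega$. The roughness of the electrode is one of the oldest explanations proposed for it \cite{deLevie}.

This article shows that fractal geometry alone does produce such a term, and identifies its exponent. We use the standard model. The electrolyte fills a bounded domain $\Omega\subset\R^d$, $d\geq2$, between the electrode $\Gamma$ and a smooth counter-electrode $\Gamma_0$. The potential $u_s$ solves
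\begin{equation}\label{eq.model}
\left\{\begin{array}{cl}
\Delta u_s=0&\text{in }\Omega,\\[2pt]
u_s=0&\text{on }\Gamma_0,\\[2pt]
\frac{\partial u_s}{\partial n}=s(1-u_s)\,\sigma&\text{on }\Gamma.
\end{array}\right.
\end{equation}
The measure $\sigma$ describes the capacitance of the interface, and $s=i\omega$ in suitable units. Positive values of $s$ describe diffusion toward a partially absorbing membrane or catalyst. The impedance $Z(s)$ is the inverse of the total current. As $s\to\infty$, it tends to the resistance $Z_\infty$ of the Dirichlet problem, and the question is to find the next term.
\par\medskip

\noindent\textbf{The prediction of Halsey and Leibig.}
Several conflicting relations between $\beta$ and the dimension $D$ of $\Gamma$ were derived from equivalent circuits and scaling arguments \cite{LeMehaute,Liu,Nyikos,Sapoval}. The best known one is $\beta=1/D$ for planar curves. Halsey and Leibig \cite{HL} argued that $D$ alone does not determine $\beta$. Their formula involves the correlation dimension $\tau$ of the harmonic measure $\nu$ of $\Gamma$, that is, the exponent such that
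\begin{equation}\label{eq.tau}
I(r):=\int_\Gamma\nu(B(x,r))\dd\nu(x)=r^{\tau+o(1)}\qquad\text{as }r\to0 .
\end{equation}
In the plane, it reads $\beta=\tau/D$. The same scaling in $\R^d$ gives
\begin{equation}\label{eq.beta}
\beta=\frac{\tau-d+2}{D-d+2}.
\end{equation}
The value $1/D$ would result if $\tau$ were replaced by the Hausdorff dimension of $\nu$, which equals $1$ by Makarov's theorem \cite{Makarov}. Combining \eqref{eq.beta} with quantum gravity methods, Duplantier \cite{Dup1,Dup2} predicted $\beta=11/16$ for a critical percolation cluster. Random walk simulations reported in \cite{Dup2} give $\beta\approx0.69$.
\par\medskip

\noindent\textbf{Earlier mathematical results.}
The spectral representation of the impedance was developed in \cite{FS,GFS}, and the Robin problem in rough domains was studied in \cite{BBC,DDEMM}. The closest work to ours is that of David, Decio, Engelstein, Filoche, Mayboroda and Michetti \cite{Lungs}. They consider real $s$ and prefractal uniform domains in dimension $d\geq3$. In the range where the fractal scales are active, they prove that the difference between the Dirichlet and Robin currents is comparable to $r^{2-d}I(r)$, where $r$ is defined by $s\,\sigma(B(x,r))\approx r^{d-2}$. This is the order of magnitude behind \eqref{eq.beta}.

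Such bounds do not imply that the phase is constant. For instance, the function $\sum_{n\geq0}q^{-\beta n}/(1+sq^{-n})$ is of order $|s|^{-\beta}$ in the right half-plane. Yet for large $q$, its argument on the imaginary axis oscillates over nearly all of $(-\pi/2,0)$. Moreover, the interfaces of critical planar models do not bound uniform domains. To our knowledge, neither the expansion \eqref{eq.cpa} for \eqref{eq.model} on a fractal boundary nor Duplantier's value has been proved before.
\par\medskip

\noindent\textbf{Contents of this article.}
We treat two classes of electrodes.
\begin{enumerate}[(i)]
\item For conformally self-similar electrodes in any dimension, we prove that
$$Z(s)=Z_\infty+s^{-\beta}\big(P(s)+o(1)\big),$$
with $\beta$ given by \eqref{eq.beta}. The function $P$ is a positive constant as soon as the scaling ratios of $\Gamma$ are incommensurable. Otherwise it is log-periodic, and we bound its effect on the phase explicitly.
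\item For planar curves under mild regularity assumptions, we prove the relation $\beta=\tau/D$ at the level of exponents. We deduce the value of $\beta$ for $\mathrm{SLE}_\kappa$ loops, $0<\kappa<4$.
\end{enumerate}

The main point in (i) is the existence of the limit. The difference between the Dirichlet and Robin capacities of $\Gamma$ is the value of a maximization problem, whose localized version is a superadditive set function. We construct a measure on $\Gamma$ that scales in the same way as this set function. We then fill a small ball with copies of itself at many well separated scales, each scale being tuned so that the copy nearly realizes the upper limit. Superadditivity forces the lower and upper limits to agree. The filling procedure is modeled on the packing arguments of Lieb and Lebowitz \cite{LL} and of Ornstein and Weiss \cite{OW}. It requires neither a Markov partition nor a rate for the localization error.
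\par\medskip

\noindent\textbf{Organization of the article.}
Section \ref{sec.setting} introduces the two classes of electrodes and the variational description of the impedance. The results are stated in Section \ref{sec.results}. They are proved in Section \ref{sec.ss} for self-similar electrodes and in Section \ref{sec.planar} for planar curves. Section \ref{sec.concl} lists the questions that remain open.

\section{Setting of the problem and preliminaries}\label{sec.setting}

\noindent Throughout, $\Omega\subset\R^d$ is a bounded domain whose boundary is the disjoint union of two nonempty compact sets $\Gamma$ and $\Gamma_0$, and $\Omega$ is smooth near $\Gamma_0$. Balls are open. The letters $c,C$ denote positive constants that may depend on $\Omega$ and $\sigma$. We write $a\asymp b$ when $cb\leq a\leq Cb$, and $a=e^{\pm\e}b$ when $e^{-\e}b\leq a\leq e^{\e}b$.

\subsection{Two classes of electrodes}\label{sec.classes}

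A \emph{local symmetry} is an injective conformal map $\phi:B\to\R^d$, defined on a ball $B$ centered on $\Gamma$, such that $B$ and $\phi(B)$ do not meet $\Gamma_0$ and
$$\phi(B\cap\Omega)=\phi(B)\cap\Omega .$$
Conformal means holomorphic or antiholomorphic if $d=2$, and M\"obius if $d\geq3$. The scaling factor is denoted by $|\phi'|$. Note that $\phi(B\cap\Gamma)=\phi(B)\cap\Gamma$, and that restrictions and compositions of local symmetries are local symmetries. We call the electrode \emph{self-similar} if the following two conditions hold.
\begin{itemize}
\item[(H1)] The domain $\Omega$ is uniform. For some $D\in(d-2,d)$, the measure $\sigma$ is the $D$-dimensional Hausdorff measure on $\Gamma$, and $\sigma(B(x,r))\asymp r^D$ for $x\in\Gamma$ and $r\leq1$.
\item[(H2)] There exist $r_0,c_0>0$ such that, for all $x,y\in\Gamma$ and $r,r'\in(0,r_0]$, there is a local symmetry $\phi:B(x,r)\to B(y,r')$ with $|\phi'(x)|\geq c_0r'/r$.
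\end{itemize}
Recall that $\Omega$ is uniform if any $x,y\in\Omega$ are joined by a curve of length at most $C|x-y|$ whose points $z$ satisfy $\dist(z,\partial\Omega)\geq c\min(|z-x|,|z-y|)$. Condition (H2) says that every part of the electrode contains a copy of every other part. It is a conformal form of the quasi-self-similarity of \cite{Sullivan,Falconer}. We may decrease $r_0$ at will, and we set
$$\delta:=D-d+2>0 .$$

A \emph{multiplier} is a number $|\psi'(p)|<1$, where $\psi$ is a local symmetry with a fixed point $p\in\Gamma$. We denote by $G$ the closed subgroup of the multiplicative group $(0,\infty)$ generated by all multipliers. Multipliers exist, see the proof of Lemma \ref{lem.tune}. Hence either $G=(0,\infty)$, which is the \emph{non-lattice} case, or $G=\lambda^{\mathbb Z}$ for some $\lambda\in(0,1)$.

\begin{example}\label{ex}
The following classical sets satisfy (H1) and (H2).
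\begin{enumerate}[(i)]
\item \emph{Snowflakes.} Fix $b\in(0,1/3]$. Starting from an equilateral triangle, repeatedly replace the middle fraction $b$ of each side by the two other sides of an outward equilateral triangle. The limit is an Ahlfors regular quasicircle. A small disk centered on it meets only two adjacent arcs of the construction, of size comparable to its radius. These can be chosen similar to two consecutive arcs of the generator, and such pairs occur inside every arc. This gives (H2). The numbers $b$ and $(1-b)/2$ are multipliers, so that the electrode is non-lattice for $b=1/4$, say. The von Koch snowflake corresponds to $b=1/3$.
\item \emph{Cantor sets.} Let $\Gamma\subset\R^d$ be a strongly separated self-similar set with $D>d-2$, and let $\Omega$ be its complement in a large ball. The contraction ratios are multipliers.
\item \emph{Julia sets} of $z^2+c$, for $c\neq0$ inside the main cardioid. The local symmetries are compositions of iterates and inverse branches \cite{Sullivan}. These electrodes are non-lattice \cite{OhWinter}.
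\item \emph{Limit sets} of convex cocompact M\"obius groups that are quasiconformal images of a sphere \cite{Sullivan79}. They include connected fractal surfaces in $\R^3$, and they are non-lattice \cite{Kim}.
\end{enumerate}
\end{example}

For the second class, $d=2$ and $\Gamma,\Gamma_0$ are Jordan curves. Let $\T=\R/\mathbb Z$, and let $f$ be a conformal map from a cylinder $\T\times(0,h)$, with coordinate $z=x+iy$, onto $\Omega$. It extends to a homeomorphism of the closures, and we arrange that $\T=\T\times\{0\}$ is mapped onto $\Gamma$. We assume the following.
\begin{itemize}
\item[(H3)] The map $f$ is H\"older continuous on $\T$. The measure $\sigma$ is finite, and there exists $D>0$ such that, for every small $\e>0$, every ball $B(x,r)$ and every arc $\gamma\subset\Gamma$,
$$\sigma(B(x,r))\leq C_\e r^{D-\e},\qquad(\diam\gamma)^{D+\e}\leq C_\e\sigma(\gamma).$$
\end{itemize}

Let $\E(u,v)=\int_\Omega\nabla u\cdot\nabla v\dd x$ and $\E(v)=\E(v,v)$. We define
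$$\V=\big\{v\in H^1(\Omega)\cap C(\overline\Omega):\ v=0\text{ on }\Gamma_0\big\},$$
and we denote by $V$ the completion of $\V$ for the norm $\E^{1/2}$. In both classes, $\Omega$ is regular for the Dirichlet problem by Wiener's criterion, and the trace inequality
\begin{equation}\label{eq.trace}
\int_\Gamma v^2\dd\sigma\leq C\E(v),\qquad v\in\V,
\end{equation}
holds. Its proof is recalled in Lemma \ref{lem.upper} and in Section \ref{sec.det}. Thus the elements of $V$ have traces in $L^2(\sigma)$.

\subsection{The equilibrium potential and harmonic measure}

Let $\chi\in\V$ be the harmonic function equal to $1$ on $\Gamma$ and to $0$ on $\Gamma_0$, and let $Z_\infty=1/\E(\chi)$. If $v\in\V$ is nonnegative on $\Gamma$ and $t>0$, Dirichlet's principle gives
$$\E(\chi)\leq\E(\min(\chi+tv,1))\leq\E(\chi+tv),$$
so that $\E(\chi,v)\geq0$. Hence there is a finite positive measure $\nu$ on $\Gamma$ such that
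\begin{equation}\label{eq.nu}
\E(\chi,v)=\int_\Gamma v\dd\nu,\qquad v\in\V .
\end{equation}
Let $g=1-\chi$ in $\Omega$ and $g=0$ elsewhere. Then $\Delta g=\nu$ in $\R^d\setminus\Gamma_0$. The support of $\nu$ is $\Gamma$, by the minimum principle.

We shall use the following comparison. Let $B$ be a ball disjoint from $\Gamma_0$, and let $g_1,g_2$ be continuous in $B$, harmonic in $B\cap\Omega$ and zero in $B\setminus\Omega$. Then
\begin{equation}\label{eq.compare}
g_1\leq g_2\ \text{ in }B\quad\Longrightarrow\quad\Delta g_1\leq\Delta g_2\ \text{ in }B,
\end{equation}
because $g_2-g_1$ is subharmonic. Near $\Gamma$, the function $g$ is comparable to the Green's function with any fixed pole. Therefore $\nu$ is comparable to the usual harmonic measure on $\Gamma$.

For a Borel set $A$, let $I(A,r)=\int_A\nu(B(x,r))\dd\nu(x)$, so that $I(r)=I(\Gamma,r)$. An \emph{$r$-net} of a set is a maximal subset whose points $x_j$ are at mutual distance at least $r$. The balls $B_j=B(x_j,r)$ cover the set, and the doubled balls $2B_j$ have bounded overlap. For an $r$-net of $\Gamma$ and for $L\geq1$,
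\begin{equation}\label{eq.net}
I(r)\asymp\sum_j\nu(B_j)^2,\qquad I(Lr)\leq CL^dI(r).
\end{equation}
Both facts follow from the Cauchy--Schwarz inequality, by comparison with $\sum_Q\nu(Q)^2$ over a grid of cubes of diameter $r/2$.

\subsection{The Robin capacity and the impedance}

For $s\in\C\setminus(-\infty,0]$, the solution of \eqref{eq.model} is the element $u_s$ of the complexification of $V$ such that
$$\E(u_s,v)=s\int_\Gamma(1-u_s)v\dd\sigma\qquad\text{for all }v\in V .$$
The total current is $Y(s)=s\int_\Gamma(1-u_s)\dd\sigma$, and $Z(s)=1/Y(s)$. For $s>0$, the quantity $Y(s)$ is the Robin capacity of $\Gamma$, as defined for smooth boundaries in \cite{BDM}. We work with its deficit $F(s)=\E(\chi)-Y(s)$, in terms of which
\begin{equation}\label{eq.ZF}
Z(s)-Z_\infty=\frac{Z_\infty^2F(s)}{1-Z_\infty F(s)} .
\end{equation}
For $s>0$ and $w\in\V$, we set
$$\E_s(w)=\E(w)+s\int_\Gamma w^2\dd\sigma,\qquad J_s(w)=2\int_\Gamma w\dd\nu-\E_s(w).$$

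\begin{lemma}\label{lem.F}
The solution $u_s$ exists and is unique, and the following facts hold.
\begin{enumerate}[(i)]
\item The function $F$ is holomorphic, and $\operatorname{Im}F(s)\leq0$ when $\operatorname{Im}s>0$. If $|\arg s|\leq\theta<\pi$, then
\begin{equation}\label{eq.sector}
\cos(\theta/2)\,F(|s|)\leq|F(s)|\leq F(|s|)/\cos(\theta/2).
\end{equation}
\item For $s>0$, the function $w_s=\chi-u_s$ is harmonic, and it is a limit in $V$ of nonnegative elements of $\V$. Moreover $F(s)=\E_s(w_s)$, and $F(s)-J_s(w)=\E_s(w-w_s)$ for $w\in\V$. In particular,
\begin{equation}\label{eq.var}
F(s)=\sup_{w\in\V}J_s(w)=\sup_{w\in\V\setminus\{0\}}\frac{\big(\int_\Gamma w\dd\nu\big)^2}{\E_s(w)} .
\end{equation}
\item For $s>0$ and $0<r<\frac12\dist(\Gamma,\Gamma_0)$,
\begin{equation}\label{eq.lower}
F(s)\geq\frac{c\,I(r)}{r^{d-2}+s\sup_{x\in\Gamma}\sigma(B(x,2r))}.
\end{equation}
\end{enumerate}
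\end{lemma}

\begin{proof}
\textit{Proof of (i).} By \eqref{eq.trace}, the identity $\E(Tu,v)=\int_\Gamma uv\dd\sigma$ defines a bounded, self-adjoint, nonnegative operator $T$ on $V$. The equation for $u_s$ is equivalent to $(1+sT)w_s=\chi$, which has a unique solution. Testing it with $\chi$ gives
$$F(s)=\E(w_s,\chi)=\int_{[0,\infty)}\frac{\dd m(t)}{1+st},$$
where $m$ is the spectral measure of $\chi$. We have $\cos(\theta/2)(1+|s|t)\leq|1+st|\leq1+|s|t$, and the arguments of the numbers $1+st$ lie in an interval of length at most $\theta$. This proves (i). Since $T\chi\neq0$, we also see that $Y(s)=\int st(1+st)^{-1}\dd m(t)$ does not vanish.

\textit{Proof of (ii).} The identities follow from \eqref{eq.nu} and from $\E(w_s,v)+s\int_\Gamma w_sv\dd\sigma=\E(\chi,v)$. They show that maximizing sequences of $J_s$ converge to $w_s$. These can be taken nonnegative, since $J_s(|w|)\geq J_s(w)$.

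\textit{Proof of (iii).} Take an $r$-net of $\Gamma$, and cut-off functions $0\leq\psi_j\leq1$ equal to $1$ on $B_j$, supported in $2B_j$, with $|\nabla\psi_j|\leq2/r$. Let $w=\sum_j\nu(B_j)\psi_j$ and $S=\sum_j\nu(B_j)^2$. Then $\int_\Gamma w\dd\nu\geq S$, and bounded overlap gives $\E_s(w)\leq CS(r^{d-2}+s\sup_j\sigma(2B_j))$. We conclude with \eqref{eq.var} and \eqref{eq.net}.
\end{proof}

\section{Statement of the main results}\label{sec.results}

\noindent In the statements below, all limits as $s\to\infty$ are uniform in each sector $|\arg s|\leq\theta<\pi$. They cover both the electrochemical case $s=i\omega$ and the diffusive case $s>0$.

\subsection{Self-similar electrodes}

Our first result is the law of Halsey and Leibig.

\begin{theorem}\label{thm.ss}
Assume (H1) and (H2). There exists $\tau\in(d-2,D]$ such that $I(r)\asymp r^\tau$ for $r\leq1$. With $\beta=(\tau-d+2)/\delta$, the following facts hold.
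\begin{enumerate}[(i)]
\item There is a holomorphic function $P$ on $\C\setminus(-\infty,0]$, without zeros and positive on $(0,\infty)$, such that $P(\rho^\delta s)=P(s)$ for all $\rho\in G$ and
$$Z(s)=Z_\infty+s^{-\beta}\big(P(s)+o(1)\big)\qquad\text{as }s\to\infty .$$
\item In the non-lattice case, $P$ is a constant $K>0$. In particular,
$$Z(i\omega)=Z_\infty+K(i\omega)^{-\beta}+o(\omega^{-\beta})\qquad\text{as }\omega\to+\infty .$$
\item In all cases, if $\lambda\in G\cap(0,1)$ and $\ell=\delta\log(1/\lambda)$, then
$$\limsup_{\omega\to+\infty}\Big|\arg\big(Z(i\omega)-Z_\infty\big)+\frac{\beta\pi}2\Big|\leq\sum_{k=1}^\infty\frac1{\cosh(\pi^2k/\ell)} .$$
\end{enumerate}
\end{theorem}

For the von Koch snowflake, we may take $\lambda=1/3$, so that $\ell=\log4$. The sum in (iii) is then less than $1.7\cdot10^{-3}$ radians, which is less than a tenth of a degree.

\subsection{Planar curves and SLE electrodes}

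The next result uses neither self-similarity nor uniformity.

\begin{theorem}\label{thm.planar}
Assume (H3). Then
$$|Z(s)-Z_\infty|=|s|^{o(1)}\,I\big(|s|^{-1/D}\big)\qquad\text{as }s\to\infty .$$
Thus $|Z(s)-Z_\infty|=|s|^{-\beta+o(1)}$ for some $\beta$ if and only if the exponent $\tau$ in \eqref{eq.tau} exists, and then $\beta=\tau/D$.
\end{theorem}

We apply it to Zhan's $\mathrm{SLE}_\kappa$ loop measure \cite{ZhanLoop}. For $\kappa<4$, this is a $\sigma$-finite measure on Jordan curves of dimension $D=1+\kappa/8$. Almost every loop carries its natural length, which is its $D$-dimensional Minkowski content measure \cite{LR,ZhanLoop}. We set
\begin{equation}\label{eq.taukappa}
\tau_\kappa=\frac12+\frac1{1+q},\qquad\text{where}\quad q=\sqrt{1+\frac{16\kappa}{(4+\kappa)^2}} .
\end{equation}

\begin{theorem}\label{thm.sle}
Let $0<\kappa<4$ and $\beta=\tau_\kappa/(1+\kappa/8)$. For almost every $\mathrm{SLE}_\kappa$ loop $\Gamma$, equipped with its natural length $\sigma$, and for every smooth Jordan curve $\Gamma_0$ that lies inside $\Gamma$ or surrounds it,
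$$|Z(s)-Z_\infty|=|s|^{-\beta+o(1)}\qquad\text{as }s\to\infty,$$
and
$$\lim_{W\to\infty}\frac1{\log W}\int_1^W\arg\big(Z(i\omega)-Z_\infty\big)\frac{\dd\omega}\omega=-\frac{\beta\pi}2 .$$
\end{theorem}

For $\kappa=8/3$, the loop measure is a multiple of Werner's measure, which describes the outer boundaries of Brownian loops and of critical percolation clusters in the scaling limit \cite{Werner,ZhanLoop}. In this case $q=7/5$ and $\tau_\kappa=11/12$, so that $\beta=11/16$, as predicted by Duplantier. Since $\tau_\kappa<1$, the formula $\beta=1/D$ fails for every $\kappa\in(0,4)$.

\section{Proofs of the results about self-similar electrodes}\label{sec.ss}

\noindent In this section, (H1) and (H2) are in force. We first determine how harmonic measure transforms under local symmetries. We then localize the deficit $F$, and prove that its localized version converges after normalization.

\subsection{Preliminary estimates about harmonic measure}

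We use the boundary Harnack principle of Aikawa \cite[Theorems 1 and 2]{Aikawa} in the following form. There exist $C,\alpha,t_0>0$ with this property. Let $x\in\Gamma$ and $r\leq r_0$, and let $g_1,g_2$ be positive harmonic functions in $\Omega\cap B(x,r)$ that vanish continuously on $\Gamma\cap B(x,r)$. Then
\begin{equation}\label{eq.bhp}
\sup_{\Omega\cap B(x,tr)}\frac{g_1}{g_2}\leq(1+Ct^\alpha)\inf_{\Omega\cap B(x,tr)}\frac{g_1}{g_2},\qquad0<t\leq t_0 .
\end{equation}
The use of such estimates on self-similar boundaries goes back to Carleson \cite{Carleson}.

\begin{lemma}\label{lem.dist}
For each $\e\in(0,1/2]$, there exists $\vartheta_\e\in(0,1/2]$ with the following property. Let $\phi$ be a local symmetry on $B(x,r)$, $r\leq r_0$, and let $\rho=|\phi'(x)|$. There is a number $a>0$ such that, for all points $z,z'$ and Borel subsets $A$ of $B(x,\vartheta_\e r)$,
\begin{equation}\label{eq.dist}
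|\phi(z)-\phi(z')|=e^{\pm\e}\rho\,|z-z'|,\qquad\nu(\phi(A))=e^{\pm\e}a\,\nu(A).
\end{equation}
\end{lemma}

\begin{proof}
The first estimate follows from Koebe's distortion theorem if $d=2$. If $d\geq3$, it follows from the fact that $\phi$ is either a similarity, or a similarity composed with an inversion centered outside $B(x,r)$.

The Kelvin transform $g_\phi=|\phi'|^{(d-2)/2}g\circ\phi$ is continuous in $B(x,r)$. It is positive and harmonic in $\Omega\cap B(x,r)$, and it vanishes outside $\Omega$. Its Laplacian is $|\phi'|^{(2-d)/2}$ times the measure $A\mapsto\nu(\phi(A))$. By \eqref{eq.bhp}, if $\vartheta_\e$ is small enough, then $g_\phi=e^{\pm\e/2}a'g$ in $B(x,\vartheta_\e r)$ for some $a'>0$. By \eqref{eq.compare}, $\Delta g_\phi=e^{\pm\e/2}a'\nu$ in this ball. The second estimate follows with $a=a'\rho^{(d-2)/2}$, after decreasing $\vartheta_\e$.
\end{proof}

Since $\phi$ is an open map, \eqref{eq.dist} also gives
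\begin{equation}\label{eq.balls}
B(\phi(z),e^{-\e}\rho t)\subset\phi(B(z,t))\subset B(\phi(z),e^{\e}\rho t)\qquad\text{if }B(z,t)\subset B(x,\vartheta_\e r).
\end{equation}
We set $r_1=\frac12\vartheta_{1/2}r_0$.

\begin{lemma}\label{lem.corr}
The measure $\nu$ is doubling on $\Gamma$. There exists $\tau\in(d-2,D]$ such that $I(t)\asymp t^\tau$ for $t\leq1$, and
\begin{equation}\label{eq.corr}
I(B(x,r),tr)\asymp t^\tau\nu(B(x,r))^2,\qquad x\in\Gamma,\quad r\leq r_1,\quad t\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $B=B(x,r)$ and $B'=B(y,r')$, with $x,y\in\Gamma$ and $r,r'\leq r_1$. Apply (H2) to $B(x,2r/\vartheta_{1/2})$ and $B'$. By Lemma \ref{lem.dist}, we obtain a map $\phi:2B\to B'$ that multiplies distances by a factor $\asymp r'/r$ and multiplies $\nu$ by a factor $\asymp a$.

Take first $r'=r_1$. Then $\phi(B)$ contains a ball of fixed radius centered on $\Gamma$. As $\nu$ has full support, $\nu(\phi(2B))\leq\nu(\Gamma)\leq C\nu(\phi(B))$. Thus $\nu(2B)\leq C\nu(B)$.

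For general $r'$, doubling gives $a\nu(B)\asymp\nu(B')$. It also gives $a\nu(B(z,tr))\asymp\nu(B(\phi(z),tr'))$ for $z\in\Gamma\cap B$. Integrating in $z$, we get
$$\frac{I(B,tr)}{\nu(B)^2}\leq C\,\frac{I(B',tr')}{\nu(B')^2}.$$
By symmetry, the two ratios are comparable. Summing over an $r_1$-net shows that both are $\asymp I(tr_1)\asymp I(t)$. Summing now over an $r$-net and using \eqref{eq.net}, we find $I(tr)\asymp I(t)I(r)$. By \eqref{eq.net}, this extends to all $r,t\leq1$. The sequence $\log I(2^{-n})$ is therefore additive up to a bounded error. By Fekete's lemma, it is linear up to a bounded error. This proves $I(t)\asymp t^\tau$ and \eqref{eq.corr}.

An $r$-net of $\Gamma$ has at most $Cr^{-D}$ points, so that $\tau\leq D$ by the Cauchy--Schwarz inequality. Finally, since $D>d-2$, the set $\Gamma$ satisfies the capacity density condition. Hence $g\leq C\dist(\cdot,\Gamma)^{\alpha'}$ for some $\alpha'>0$, see \cite[Chapter 6]{HKM}. Testing $\Delta g=\nu$ with a cut-off function gives $\nu(B(x,r))\leq Cr^{d-2+\alpha'}$. Thus $\tau\geq d-2+\alpha'$.
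\end{proof}

We now construct the measure that will serve as a volume in the packing argument.

\begin{lemma}\label{lem.mu}
There is a finite measure $\mu$ on $\Gamma$ such that
\begin{equation}\label{eq.mu}
\mu(B(x,r))\asymp r^{-\tau}\nu(B(x,r))^2,\qquad x\in\Gamma,\quad r\leq r_1 .
\end{equation}
In particular, $\mu$ is doubling. Moreover, in the situation of Lemma \ref{lem.dist},
\begin{equation}\label{eq.muscale}
\mu(\phi(A))=e^{\pm(2+\tau)\e}a^2\rho^{-\tau}\mu(A),\qquad A\subset B(x,\vartheta_\e r).
\end{equation}
\end{lemma}

\begin{proof}
Consider the measures
$$\dd\mu_n(z)=\Big(\frac1n\int_{e^{-n}}^1t^{-\tau}\nu(B(z,t))\frac{\dd t}t\Big)\dd\nu(z).$$
Their masses are bounded, and we let $\mu$ be the weak limit of a subsequence. By \eqref{eq.corr}, the upper and lower limits of $\mu_n(B(x,r))$ are both $\asymp r^{-\tau}\nu(B(x,r))^2$. Applying this with the radii $r$ and $r/2$ gives \eqref{eq.mu}.

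Let $\psi\geq0$ be continuous, with compact support in $B(x,\vartheta_\e r)$. For $z$ in this support and small $t$, \eqref{eq.dist} and \eqref{eq.balls} give
$$e^{-\e}a\,\nu(B(z,e^{-\e}t/\rho))\leq\nu(B(\phi(z),t))\leq e^{\e}a\,\nu(B(z,e^{\e}t/\rho)).$$
We insert this in $\int\psi\circ\phi^{-1}\dd\mu_n$, and change variables in $z$ and $t$. As $t^{-\tau}I(t)$ is bounded, changing the endpoints of the $t$-integral by fixed factors costs $O(1/n)$. In the limit,
$$\int\psi\circ\phi^{-1}\dd\mu=e^{\pm(2+\tau)\e}a^2\rho^{-\tau}\int\psi\dd\mu,$$
which is \eqref{eq.muscale}.
\end{proof}

\subsection{Localization of the deficit}

By Jones' theorem \cite{Jones}, the uniform domain $\Omega$ is an $H^1$ extension domain. Hence $H^1(\Omega)$ embeds compactly in $L^2(\Omega)$, and $\E^{1/2}$ is equivalent to the $H^1$ norm on $V$. Each $w\in\V$ has an extension $\widetilde w$ with $\|\widetilde w\|_{H^1(\R^d)}^2\leq C\E(w)$.

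The bound \eqref{eq.twosided} below is the counterpart of the flux estimate of \cite{Lungs}. We need a localized form of it, which we obtain by a dyadic argument in the spirit of Wolff's inequality \cite{HW}.

\begin{lemma}\label{lem.upper}
The trace inequality \eqref{eq.trace} holds. Let $r=s^{-1/\delta}\leq r_1$, let $A\subset\Gamma$ be compact, and let $A_r$ be its open $r$-neighborhood. Then
\begin{equation}\label{eq.upper}
\Big(\int_A|w|\dd\nu\Big)^2\leq C\mu(A_r)\,s^{-\beta}\,\E_s(w),\qquad w\in\V .
\end{equation}
Consequently,
\begin{equation}\label{eq.twosided}
F(s)\asymp s^{-\beta}\qquad\text{for large }s>0.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\Gamma$, let $M_tw(x)$ be the mean of $w$ over $\Omega\cap B(x,t)$, and let
$$e_t(x)^2=t^{2-d}\int_{B(x,t)}|\nabla\widetilde w|^2\dd z .$$
Uniformity gives $|\Omega\cap B(x,t)|\geq ct^d$. The Poincar\'e inequality in balls then yields $|M_tw-M_{t/2}w|\leq Ce_t$. As $w$ is continuous, we obtain, with $t_k=2^{-k}r$,
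\begin{equation}\label{eq.telescope}
|w-M_rw|\leq C\sum_{k\geq0}e_{t_k}\qquad\text{on }\Gamma .
\end{equation}
By Fubini's theorem and the bound $\sigma(B(z,t))\leq Ct^D$, we have $\|e_t\|^2_{L^2(\sigma)}\leq Ct^\delta\E(w)$. Hence
\begin{equation}\label{eq.approx}
\|w-M_rw\|^2_{L^2(\sigma)}\leq Cr^\delta\E(w).
\end{equation}
The choice $r=r_1$ gives \eqref{eq.trace}.

For a function $b$ on $\Gamma$, let $\|b\|_t^2=\int_\Gamma b(x)^2\,\nu(B(x,t))^{-1}\dd\nu(x)$. By Fubini's theorem and doubling, every positive measure $m$ satisfies
\begin{equation}\label{eq.fubini}
\int_\Gamma\frac{m(B(x,2t))}{\nu(B(x,t))}\dd\nu(x)\leq Cm(\R^d).
\end{equation}
In particular $\|e_t\|_t^2\leq Ct^{2-d}\E(w)$. Next, $|M_rw(x)-M_rw(x')|\leq Ce_{2r}(x)$ for $x'\in\Gamma\cap B(x,r)$. Averaging in $x'$ with respect to $\sigma$ gives
$$|M_rw(x)|^2\leq Ce_{2r}(x)^2+Cr^{-D}\int_{B(x,r)}|M_rw|^2\dd\sigma .$$
Since $r^{-D}=sr^{2-d}$, it follows from \eqref{eq.fubini} and \eqref{eq.approx} that $\|M_rw\|_r^2\leq Cr^{2-d}\E_s(w)$.

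For $t\leq r$, a $t$-net of $A$ and \eqref{eq.mu} give
$$I(A,t)\leq C\sum_j\nu(B_j)^2\leq Ct^\tau\mu(A_r).$$
Moreover $\int_A|b|\dd\nu\leq I(A,t)^{1/2}\|b\|_t$ by the Cauchy--Schwarz inequality. We apply this to $M_rw$ and to each term of \eqref{eq.telescope}, and find
$$\int_A|w|\dd\nu\leq C\mu(A_r)^{1/2}\E_s(w)^{1/2}\sum_{k\geq0}t_k^{(\tau-d+2)/2}.$$
The series converges because $\tau>d-2$, and $r^{\tau-d+2}=s^{-\beta}$. This proves \eqref{eq.upper}. The upper bound in \eqref{eq.twosided} follows from \eqref{eq.var}, and the lower bound from \eqref{eq.lower}.
\end{proof}

The next lemma makes the errors produced by cut-off functions negligible. An improved $L^2$ estimate plays the same role for small Robin patches in \cite{BDM}. Here a qualitative version is enough.

\begin{lemma}\label{lem.L2}
As $s\to+\infty$, $\|w_s\|_{L^2(\Omega)}^2=o(s^{-\beta})$.
\end{lemma}

\begin{proof}
The functions $F(s)^{-1/2}w_s$ are bounded in $V$. Let $w$ be a weak limit along a sequence $s\to\infty$. It is nonnegative and harmonic, it vanishes on $\Gamma_0$, and $\E(w,\chi)=\lim F(s)^{1/2}=0$. Let $\psi$ be a smooth function equal to $1$ near $\Gamma$ and to $0$ near $\Gamma_0$. Since $\chi-\psi\in H^1_0(\Omega)$,
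$$0=\E(w,\chi)=\E(w,\psi-1)=-\int_{\Gamma_0}\frac{\partial w}{\partial n}.$$
Hopf's lemma forces $w=0$. We conclude by the compactness of the embedding in $L^2(\Omega)$ and \eqref{eq.twosided}.
\end{proof}

For an open set $O\subset\R^d$, let $F(s;O)$ be defined by \eqref{eq.var}, with $w$ restricted to functions whose support in $\overline\Omega$ is contained in $O$. The first expression in \eqref{eq.var} shows that
\begin{equation}\label{eq.super}
\sum_iF(s;O_i)\leq F(s;O)\leq F(s)\qquad\text{for disjoint open sets }O_i\subset O .
\end{equation}
The second one shows that
\begin{equation}\label{eq.lip}
F(s';O)=e^{\pm\e}F(s;O)\qquad\text{if }s'=e^{\pm\e}s .
\end{equation}

\begin{lemma}\label{lem.loc}
\begin{enumerate}[(i)]
\item Let $B_1,\dots,B_n$ be disjoint balls with $\mu(\Gamma\setminus\bigcup_iB_i)<\e$. Then
$$\limsup_{s\to+\infty}s^\beta\Big(F(s)-\sum_iF(s;B_i)\Big)\leq C\e^{1/2}.$$
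\item In the situation of Lemma \ref{lem.dist}, let $B=B(x,b)$ with $b\leq\vartheta_\e r$. Then, for all $s>0$,
$$\frac{s^\beta F(s;\phi(B))}{\mu(\phi(B))}=e^{\pm C\e}\,\frac{(\rho^\delta s)^\beta F(\rho^\delta s;B)}{\mu(B)} .$$
\end{enumerate}
The constants $C$ depend neither on $\e$, nor on the balls, nor on $\phi$.
\end{lemma}

\begin{proof}
\textit{Proof of (i).} Choose slightly smaller concentric balls $B_i'$ such that the compact set $A=\Gamma\setminus\bigcup_iB_i'$ still satisfies $\mu(A)<\e$. Then $\mu(A_r)<\e$ for small $r$. Take $\psi_i\in C_c^\infty(B_i)$ with $0\leq\psi_i\leq1$ and $\psi_i=1$ on $B_i'$, and let $\psi=\sum_i\psi_i$.

By Lemma \ref{lem.F}, there is a nonnegative $w\in\V$, depending on $s$, with $\E_s(w-w_s)\leq F(s)/s$. By \eqref{eq.twosided} and Lemma \ref{lem.L2},
$$J_s(w)=F(s)+o(s^{-\beta}),\qquad\E_s(w)\leq Cs^{-\beta},\qquad\|w\|_{L^2(\Omega)}^2=o(s^{-\beta}).$$
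Since $\E(\psi w)^{1/2}\leq\E(w)^{1/2}+\|\nabla\psi\|_\infty\|w\|_{L^2(\Omega)}$, we have $\E_s(\psi w)\leq\E_s(w)+o(s^{-\beta})$. Therefore
$$\sum_iF(s;B_i)\geq\sum_iJ_s(\psi_iw)=J_s(\psi w)\geq F(s)-2\int_Aw\dd\nu-o(s^{-\beta}).$$
By \eqref{eq.upper}, the last integral is at most $C\e^{1/2}s^{-\beta}$ for large $s$.

\textit{Proof of (ii).} The map $w\mapsto w\circ\phi^{-1}$ is a bijection between the test functions for $B$ and those for $\phi(B)$. Up to factors $e^{\pm C\e}$, it multiplies $\int|w|\dd\nu$ by $a$, the energy $\E(w)$ by $\rho^{d-2}$, and $\int w^2\dd\sigma$ by $\rho^D$. As the suprema may be restricted to $w\geq0$, we get
$$F(s;\phi(B))=e^{\pm C\e}a^2\rho^{2-d}F(\rho^\delta s;B).$$
We divide by \eqref{eq.muscale} and use $\tau+2-d=\beta\delta$.
\end{proof}

\subsection{Local symmetries with a prescribed ratio}

We now show that a small ball contains copies of itself near every point of $\Gamma$, and at every small scale in $G$.

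\begin{lemma}\label{lem.tune}
Let $\e\in(0,1/2]$, $x\in\Gamma$ and $B^*=B(x,\vartheta_\e r_0)$. There exists $L\geq1$ such that, for all $\rho\in G$ and $y\in\Gamma$ with $B(y,L\rho)\subset B^*$, there is a local symmetry
$$\phi:B(x,r_0)\to B(y,L\rho)\qquad\text{with}\qquad|\phi'(x)|=e^{\pm6\e}\rho .$$
\end{lemma}

\begin{proof}
\textit{Step 1: Self-maps have a ratio close to $G$.}
Let $\phi:B(x,r_0)\to B^*$ be a local symmetry. Such maps exist by (H2). Since $\vartheta_\e\leq1/2$, the map $\phi$ is a strict contraction for the hyperbolic metric of $B(x,r_0)$. The iterates of $x$ thus converge to a fixed point $p\in\Gamma\cap B^*$, and $|\phi'(p)|<1$. By \eqref{eq.dist},
\begin{equation}\label{eq.nearG}
|\phi'(x)|=e^{\pm\e}\lambda\quad\text{for some multiplier }\lambda .
\end{equation}

\textit{Step 2: We approximate $G$ with finitely many multipliers.}
Fix a multiplier $\lambda_1$. The set $G\cap[\lambda_1,1]$ is compact. Hence there are multipliers $\lambda_1,\dots,\lambda_m$ and an integer $N'$ such that each of its elements equals $e^{\pm\e}\lambda^{\mathbf n}$ for some $\mathbf n\in\mathbb Z^m$ with $|n_j|\leq N'$. Here $\lambda^{\mathbf n}=\prod_j\lambda_j^{n_j}$. Given $N$, any $\rho'\in G$ smaller than $\prod_j\lambda_j^{N+N'}$ is the product of this number, of a nonnegative power of $\lambda_1$, and of an element of $G\cap[\lambda_1,1]$. Thus
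\begin{equation}\label{eq.semigroup}
\text{every small enough }\rho'\in G\text{ equals }e^{\pm\e}\lambda^{\mathbf n}\text{ for some }\mathbf n\text{ with all }n_j\geq N .
\end{equation}

\textit{Step 3: We compose the corresponding maps.}
Let $\psi_j$ be a local symmetry with multiplier $\lambda_j$ at $p_j\in\Gamma$. Let $U_j$ be a small ball centered at $p_j$ on which $\psi_j$ is a strict contraction and $\log|\psi_j'|$ is Lipschitz. By the chain rule, $\lambda_j^{-n}|(\psi_j^n)'|$ converges uniformly on $U_j$ to a positive continuous function. Set $p_0=x$, and choose local symmetries $\zeta_j:B(p_{j-1},r_0)\to U_j$ by (H2). Consider
$$\Psi_{\mathbf n}=\psi_m^{n_m}\circ\zeta_m\circ\cdots\circ\psi_1^{n_1}\circ\zeta_1 .$$
As $\min_jn_j\to\infty$, each set $\psi_j^{n_j}(U_j)$ shrinks to $p_j$, and $\lambda^{-\mathbf n}|\Psi_{\mathbf n}'(x)|$ tends to a limit $\Lambda>0$. We can therefore fix $N$ such that, when all $n_j\geq N$, the map $\Psi_{\mathbf n}$ is a local symmetry from $B(x,r_0)$ into $B(p_m,\vartheta_\e r_0)$ and $|\Psi_{\mathbf n}'(x)|=e^{\pm\e}\Lambda\lambda^{\mathbf n}$. None of these choices depends on $y$, $\rho$ or $L$.

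Now (H2) provides a local symmetry $\zeta:B(p_m,r_0)\to B(y,L\rho)$ with $|\zeta'(p_m)|\geq c_0L\rho/r_0$. Let $\phi_{\mathbf n}=\zeta\circ\Psi_{\mathbf n}$ and $\Lambda'=\Lambda|\zeta'(p_m)|$. By \eqref{eq.dist},
$$|\phi_{\mathbf n}'(x)|=e^{\pm2\e}\Lambda'\lambda^{\mathbf n}.$$
Applying \eqref{eq.nearG} to one of these maps, we find $\rho_*\in G$ with $\Lambda'=e^{\pm3\e}\rho_*$. Then $\rho/\rho_*$ belongs to $G$, and it is at most $e^{3\e}r_0/(c_0\Lambda L)$. If $L$ is large enough, \eqref{eq.semigroup} gives $\mathbf n$ with $\lambda^{\mathbf n}=e^{\pm\e}\rho/\rho_*$. The map $\phi=\phi_{\mathbf n}$ has the required properties.
\end{proof}

\subsection{The packing argument}

Fix $z>0$ and let $\Sigma=\{\rho^\delta z:\rho\in G\}$. In this subsection, upper and lower limits are taken as $s\to\infty$ in $\Sigma$.

\begin{proposition}\label{prop.pack}
There exist $\e_0,C>0$ with the following property. Let $\e\leq\e_0$ and $B=B(x,b)$, where $x\in\Gamma$, $2b\leq\vartheta_\e r_0$ and $\mu(\partial B)=0$. Then
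$$\limsup s^\beta F(s;B)\leq e^{C\e}\liminf s^\beta F(s;B).$$
\end{proposition}

\begin{proof}
Let $\Phi(s)=s^\beta F(s;B)/\mu(B)$ and $M=\limsup\Phi(s)$. This number is finite by \eqref{eq.twosided}, and we may assume that it is positive.

\textit{Step 1: Properties of the copies of $B$.}
Let $L$ be given by Lemma \ref{lem.tune}. For $\rho\in G$ and $y\in\Gamma$ with $B(y,L\rho)\subset B$, that lemma provides a set $B'=\phi(B)\subset B(y,L\rho)$, which we call a \emph{$\rho$-copy}. By Lemma \ref{lem.loc} (ii) and \eqref{eq.lip},
\begin{equation}\label{eq.copy1}
s^\beta F(s;B')\geq e^{-C\e}\,\Phi(\rho^\delta s)\,\mu(B').
\end{equation}
We choose $\e_0$ so that $e^{7\e_0}\leq2$ and $e^{2(2+\tau)\e_0}\leq2$. By \eqref{eq.balls}, $B'$ contains $B(\phi(x),\rho b/2)$. Since $\mu$ is doubling, there exists $p\in(0,1)$, independent of $y$ and $\rho$, such that
\begin{equation}\label{eq.copy2}
\mu(B')\geq p\,\mu(B(y,2L\rho)).
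\end{equation}
Let $\eta\in(0,1)$. Since $\mu(\partial B)=0$, there exists $t\in(0,b)$ such that the open $t$-neighborhood of $\partial B$ has measure at most $\eta\mu(B)$. By \eqref{eq.balls} and \eqref{eq.muscale}, every $\rho$-copy satisfies
\begin{equation}\label{eq.copy3}
\mu(\partial B')=0,\qquad\mu\big(\{\dist(\cdot,\partial B')<t\rho/2\}\big)\leq2\eta\,\mu(B').
\end{equation}

\textit{Step 2: We choose the scales.}
Let $n\geq1$. Choose $s_n,s_{n-1},\dots,s_1$ in $\Sigma$, in this order, so that
$$\Phi(s_k)\geq(1-\eta)M\quad(1\leq k\leq n),\qquad2L(s_k/s_{k-1})^{1/\delta}\leq t\quad(2\leq k\leq n).$$
Let $s\in\Sigma$ be any number so large that $2L(s_1/s)^{1/\delta}\leq t$. Set $\rho_0=1$ and $\rho_k=(s_k/s)^{1/\delta}\in G$. Then
\begin{equation}\label{eq.scales}
\rho_k^\delta s=s_k,\qquad L\rho_k\leq t\rho_j/2\qquad\text{for }0\leq j<k\leq n.
\end{equation}

\textit{Step 3: We fill $B$.}
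We define open sets $B=O_0\supset O_1\supset\dots\supset O_n$ inductively. Given $O_{k-1}$, let
$$X_k=\{y\in\Gamma:\ B(y,L\rho_k)\subset O_{k-1}\},$$
and take a $2L\rho_k$-net $\{y_i\}$ of $X_k$. The balls $B(y_i,L\rho_k)$ are disjoint. We place a $\rho_k$-copy in each of them, and we obtain $O_k$ by removing the closures of these copies from $O_{k-1}$. By \eqref{eq.copy2}, the measure removed is at least $p\mu(X_k)$.

A point of $(\Gamma\cap O_{k-1})\setminus X_k$ lies at distance less than $L\rho_k$ from $\partial B$, or from the boundary of an earlier copy. The earlier copies are disjoint subsets of $B$. Hence \eqref{eq.copy3} and \eqref{eq.scales} give $\mu(X_k)\geq\mu(O_{k-1})-3\eta\mu(B)$. It follows that
$$\mu(O_k)\leq(1-p)\mu(O_{k-1})+3p\eta\mu(B),\qquad\text{and so}\qquad\mu(O_n)\leq\big((1-p)^n+3\eta\big)\mu(B).$$

\textit{Step 4: Conclusion.}
The copies are disjoint, and their total measure is $\mu(B)-\mu(O_n)$. We sum \eqref{eq.copy1} over all of them and use \eqref{eq.super}. For every large $s\in\Sigma$, this gives
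$$\Phi(s)\geq e^{-C\e}(1-\eta)M\big(1-(1-p)^n-3\eta\big).$$
The number $p$ depends neither on $n$ nor on $\eta$. We let $s\to\infty$, then $n\to\infty$ and $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.ss}}

The statement about $I(r)$ is contained in Lemma \ref{lem.corr}.
\par\medskip

\noindent\textit{Proof of (i).} Fix $z>0$ and $\Sigma$ as above, and let $\e\leq\e_0$. Each point of $\Gamma$ is the center of arbitrarily small balls to which Proposition \ref{prop.pack} applies. By the Vitali--Besicovitch covering theorem, there are finitely many disjoint such balls $B_i$ with $\mu(\Gamma\setminus\bigcup_iB_i)<\e$. Lemma \ref{lem.loc} (i), Proposition \ref{prop.pack} and \eqref{eq.super} give, along $\Sigma$,
\begin{align*}
\limsup s^\beta F(s)&\leq\sum_i\limsup s^\beta F(s;B_i)+C\e^{1/2}\\
&\leq e^{C\e}\sum_i\liminf s^\beta F(s;B_i)+C\e^{1/2}\\
&\leq e^{C\e}\liminf s^\beta F(s)+C\e^{1/2}.
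\end{align*}
Letting $\e\to0$, we see that the limit
\begin{equation}\label{eq.P}
P(z)=Z_\infty^2\lim_{\rho\in G,\ \rho\to\infty}(\rho^\delta z)^\beta F(\rho^\delta z)
\end{equation}
exists for every $z>0$.

By \eqref{eq.sector} and \eqref{eq.twosided}, the holomorphic functions of $z$ in \eqref{eq.P} are bounded above and away from $0$ on each compact subset of $\C\setminus(-\infty,0]$, uniformly for large $\rho$. By Vitali's convergence theorem, \eqref{eq.P} holds locally uniformly in this domain. The limit $P$ has no zeros, it is positive on $(0,\infty)$, and $P(\rho^\delta z)=P(z)$ for $\rho\in G$. If $\lambda$ is a multiplier, every $s$ can be written as $\rho^\delta z$ with $\rho\in G$ and $1\leq|z|\leq\lambda^{-\delta}$. Hence $Z_\infty^2s^\beta F(s)-P(s)\to0$ uniformly in sectors. We conclude with \eqref{eq.ZF}.
\par\medskip

\noindent\textit{Proof of (ii).} If $G=(0,\infty)$, then $P$ is constant on $(0,\infty)$, and therefore everywhere.
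\par\medskip

\noindent\textit{Proof of (iii).} On the strip $|y|<\pi$, let $H(x+iy)=\log P(e^{x+iy})$, with the branch that is real for $y=0$. This function is holomorphic and $\ell$-periodic. We expand
$$\operatorname{Im}H(x+iy)=\sum_{k\in\mathbb Z}c_k(y)e^{2\pi ikx/\ell}.$$
By Cauchy's theorem, the mean of $H$ over a period does not depend on $y$, so that $c_0=0$. For $k\neq0$, harmonicity and $c_k(0)=0$ show that $c_k(y)$ is a constant multiple of $\sinh(2\pi ky/\ell)$.

For $0<y<\pi$, the function $\operatorname{Im}H-\beta y$ is a limit of arguments of $F$. By Lemma \ref{lem.F} (i), it takes values in $[-\pi,0]$. On each horizontal line, $\operatorname{Im}H$ thus differs from a constant by at most $\pi/2$. As the mean of $|\cos|$ is $2/\pi$, we get $|c_k(y)|\leq1$ for $k\neq0$. Letting $y\to\pi$, we deduce
$$|c_k(\pi/2)|\leq\frac{\sinh(\pi^2|k|/\ell)}{\sinh(2\pi^2|k|/\ell)}=\frac1{2\cosh(\pi^2k/\ell)} .$$
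Summing over $k\neq0$ bounds $|\arg P(i\omega)|$, and (iii) follows from (i).\qed

\section{Proofs of the results about planar curves}\label{sec.planar}

\noindent In this section, conformal invariance replaces the Poincar\'e and boundary Harnack inequalities of uniform domains. We use the map $f$ of Section \ref{sec.classes}. Since $\chi\circ f=1-y/h$, the measure $\nu$ is the image under $f$ of $h^{-1}\dd x$. Constants may now depend on the small parameter $\e$.

\subsection{Proof of Theorem \ref{thm.planar}}\label{sec.det}

Let $\widetilde\sigma$ be the pull-back of $\sigma$ to $\T$. By (H3), there exists $\alpha>0$ such that $\widetilde\sigma(S)\leq C|S|^\alpha$ for every arc $S\subset\T$. The proof of \eqref{eq.approx} uses only an upper bound of this kind on the measure. Applied in the cylinder, it gives \eqref{eq.trace}, by the conformal invariance of $\E$.

Let $s>0$ be large and let $r=s^{-1/D}$. By \eqref{eq.lower} and (H3),
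\begin{equation}\label{eq.pl1}
F(s)\geq c\,r^\e I(r).
\end{equation}

For the upper bound, divide $\T$ into $N=\lceil s\rceil$ arcs $S_j$ of equal $\widetilde\sigma$-measure. By (H3),
\begin{equation}\label{eq.diam}
\diam f(S_j)\leq Cs^{-1/(D+\e)} .
\end{equation}
In particular $\max_j|S_j|\to0$. For large $s$, the squares $Q_j=S_j\times(0,|S_j|)$ are therefore disjoint subsets of the cylinder.

Let $Q$ be the unit square, let $m$ be a probability measure on its bottom side, and let $v\in H^1(Q)\cap C(\overline Q)$. Then
\begin{equation}\label{eq.log}
\Big|\int v\dd m-\int_Qv\Big|^2\leq C\int_Q|\nabla v|^2\ \iint\log\frac e{|x-x'|}\dd m(x)\dd m(x').
\end{equation}
Indeed, the double integral controls $\|m\|_{H^{-1}(\R^2)}^2$, and $v-\int_Qv$ has a continuous extension whose $H^1(\R^2)$ norm is at most $C\|\nabla v\|_{L^2(Q)}$.

We rescale $Q_j$ to $Q$ and apply \eqref{eq.log} twice. When $m$ is the Lebesgue measure, the double integral is a constant. When $m$ is the normalized image of $\widetilde\sigma|_{S_j}$, an interval of length $t$ has measure at most $CNt^\alpha$. The double integral is then at most
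$$1+\int_0^1\min(1,CNt^\alpha)\frac{\dd t}t\leq C\log s .$$
Let $w\in\V$ and $v=w\circ f$. Comparing the two means of $v$ on $S_j$, we obtain
$$\frac1{|S_j|}\Big|\int_{S_j}v\dd x\Big|\leq C\Big(s\int_{S_j}v^2\dd\widetilde\sigma+\log s\int_{Q_j}|\nabla v|^2\Big)^{1/2}.$$
We multiply by $|S_j|$, sum over $j$, and use the Cauchy--Schwarz inequality. In view of \eqref{eq.var}, this gives
\begin{equation}\label{eq.pl2}
F(s)\leq C\log s\sum_j|S_j|^2 .
\end{equation}
By \eqref{eq.diam} and \eqref{eq.net},
$$\sum_j|S_j|^2=h^2\sum_j\nu(f(S_j))^2\leq C\,I\big(Cs^{-1/(D+\e)}\big)\leq Cs^{\frac2D-\frac2{D+\e}}I(r).$$
Since $\e$ is arbitrary, \eqref{eq.pl1} and \eqref{eq.pl2} yield
\begin{equation}\label{eq.pl3}
F(s)=s^{o(1)}I(s^{-1/D}).
\end{equation}
Beurling's projection theorem \cite[Chapter III]{GM} gives $I(r)\leq Cr^{1/2}$, so that $F(s)\to0$. The theorem now follows from \eqref{eq.sector} and \eqref{eq.ZF}.\qed

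\subsection{Regularity of SLE loops}

Let $0<\kappa<4$ and $D=1+\kappa/8$. With $q$ and $\tau_\kappa$ as in \eqref{eq.taukappa}, we set
$$t_*=\frac{1-q}{1+q},\qquad\xi=1-\frac{(4+\kappa)^2t_*^2}{8\kappa(1+t_*)}.$$
Since $(4+\kappa)^2/(8\kappa)=2/(q^2-1)$, we have
\begin{equation}\label{eq.algebra}
\xi=1-\frac{q-1}{(q+1)^2}>0,\qquad\frac{2-\xi}{1-t_*}=\frac{q+3}{2(q+1)}=\tau_\kappa,\qquad1+\frac{8\kappa\tau_\kappa}{(4+\kappa)^2}=\frac{(q+1)^2}4 .
\end{equation}
The following lemma transfers known results about chordal SLE to loops.

\begin{lemma}\label{lem.sle}
For almost every $\mathrm{SLE}_\kappa$ loop and every $\Gamma_0$ as in Theorem \ref{thm.sle}, the assumption (H3) holds, and moreover:
\begin{enumerate}[(i)]
\item the set of $x\in\T$ such that $|f'(x+iy)|=y^{-t_*+o(1)}$ as $y\to0$ has Hausdorff dimension at least $\xi$;
\item the function $(y|f'|)^{-a}$ is integrable over $\T\times(0,h/2)$ for every $a\in(0,\tau_\kappa)$.
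\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: Chordal SLE.}
Let $\gamma$ be a chordal $\mathrm{SLE}_\kappa$ in the unit disk, with natural length $\sigma$. Let $f_1$ be a conformal map from the upper half-plane onto one of the two components of its complement. The following facts hold almost surely. In (a), (c), (d) and (e), we restrict to an arbitrary compact subarc of $\gamma$ that avoids the endpoints, and $S$ denotes its preimage, which we may take to be a bounded interval.
\begin{enumerate}[(a)]
\item The map $f_1$ is H\"older continuous on $S$ \cite[Corollary 1.8]{GMS}.
\item The set of $x$ with $f_1(x)\in\gamma$ and $|f_1'(x+iy)|=y^{-t_*+o(1)}$ has Hausdorff dimension $\xi$ \cite[Theorem 1.1 and Corollary 1.3]{GMS}.
\item One has $\int_S|f_1'(x+iy)|^{-\tau_\kappa}\dd x\leq y^{-(1-\tau_\kappa)+o(1)}$. Indeed, by \cite[Corollary 1.9]{GMS} and \eqref{eq.algebra}, the bulk integral means spectrum at $-\tau_\kappa$ equals
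$$\tau_\kappa+\frac{(4+\kappa)^2}{4\kappa}\Big(1-\sqrt{1+\frac{8\kappa\tau_\kappa}{(4+\kappa)^2}}\Big)=\tau_\kappa-\frac2{q+1}=1-\tau_\kappa .$$
This branch of the formula applies because the derivative exponent associated with $-\tau_\kappa$ is $t_*$, and $\xi>0$.
\item In its natural parametrization, the subarc is H\"older continuous of every order less than $1/D$ \cite[Corollary 1.5]{ZhanHolder}.
\item The part of the subarc inside any ball of radius $r$ has natural length at most $C_\e r^{D-\e}$.
\end{enumerate}

Fact (e) follows from the multipoint estimate of Rezaei and Zhan \cite[Theorem 1.1]{RZ}. For points $z_1,\dots,z_n$ in a compact subset of the disk, the probability that $\gamma$ comes within distance $t$ of all of them is at most
$$C_nt^{n(2-D)}\prod_{k=2}^n\Big(\min_{j<k}|z_k-z_j|\Big)^{D-2}.$$
By integration and Fatou's lemma, $\mathbb E[\sigma(Q)^n]\leq C_nr^{nD}$ for every square $Q$ of side $r$ in a given compact subset of the disk. Markov's inequality with $n>2/\e$ and the Borel--Cantelli lemma, applied to dyadic squares, give (e).

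\textit{Step 2: Loops.}
Sample a loop $\Gamma$ from the loop measure and two points from $\sigma\otimes\sigma$. By \cite[Theorem 4.2]{ZhanLoop}, given these points, $\Gamma$ is a two-sided whole-plane $\mathrm{SLE}_\kappa$ through them. Given either of the two arcs that join the points, the other one is then a chordal $\mathrm{SLE}_\kappa$ in its complement. The measure $\sigma$ has full support and no atoms. Hence almost every loop is covered by the interiors of finitely many compact arcs, each of which is the image of a subarc as in Step 1 under a map $\Psi$ that is conformal in a neighborhood of it. By the countable stability of Hausdorff dimension, we may include arcs on which the set in (b) has dimension arbitrarily close to $\xi$.

Near such an arc, $f=\Psi\circ f_1\circ\psi$, where $\psi$ extends conformally across $\T$ by Schwarz reflection. Both $|\Psi'|$ and $|\psi'|$ are bounded above and below there, and $\Psi$ multiplies natural length by the density $|\Psi'|^D$ \cite[Lemma 2.6]{ZhanLoop}. Koebe's theorem gives $|f'(x+iy)|\asymp|f_1'(\psi(x)+iy)|$ for small $y$. Thus (a), (d) and (e) give (H3), and (b) gives (i). Finally, (c) and H\"older's inequality give
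$$\int_\T(y|f'(x+iy)|)^{-a}\dd x\leq y^{-a-\frac a{\tau_\kappa}(1-\tau_\kappa)+o(1)}=y^{-a/\tau_\kappa+o(1)},$$
which proves (ii). This transfer is deterministic, so that the exceptional set of loops does not depend on $\Gamma_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.sle}}

We use two standard facts about conformal maps. Let $S\subset\T$ be a short arc and let $z=x+iy\in S\times[|S|/2,|S|]$. Then
\begin{gather}
y|f'(z)|\leq C\diam f(S),\label{eq.B1}\\
\diam f(S')\leq Cy|f'(z)|\quad\text{for some Borel set }S'\subset S\text{ with }|S'|\geq c|S|.\label{eq.B2}
\end{gather}
To see this, let $R=\dist(f(z),\Gamma)$, so that $R\asymp y|f'(z)|$ by Koebe's theorem. Seen from $f(z)$, the harmonic measure of $f(S)$ is at least a constant $c_1>0$. By Beurling's theorem, it is at most $C(\diam f(S)/R)^{1/2}$, which gives \eqref{eq.B1}. By the same theorem, the harmonic measure of $\partial\Omega\setminus B(f(z),LR)$ is at most $c_1/2$ for a large constant $L$. Since the Poisson kernel at $z$ is at most $C/y$, the set $S'=S\cap f^{-1}(B(f(z),LR))$ satisfies \eqref{eq.B2}.
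\par\medskip

\noindent\textit{Step 1: The upper bound.}
Let $S_j$ be the arcs of Section \ref{sec.det}, and let $0<a<\tau_\kappa$. We integrate \eqref{eq.B1} over the upper half of $Q_j$ to obtain
$$|S_j|^2\leq C\big(\diam f(S_j)\big)^a\int_{Q_j}(y|f'|)^{-a}\dd x\dd y .$$
By \eqref{eq.diam}, \eqref{eq.pl2} and Lemma \ref{lem.sle} (ii), $F(s)\leq Cs^{-a/(D+\e)}\log s$. Hence $F(s)\leq s^{-\beta+o(1)}$.
\par\medskip

\noindent\textit{Step 2: The lower bound.}
By Lemma \ref{lem.sle} (i), there exists $y_0>0$ such that the set
$$X=\{x\in\T:\ |f'(x+iy)|\leq y^{-t_*-\e}\text{ for all }y<y_0\}$$
has Hausdorff dimension greater than $\xi-\e$. The same is then true of its lower box dimension. For every small $y$, there are thus at least $y^{-\xi+\e}$ disjoint arcs of length $y$ centered on $X$. By \eqref{eq.B2}, each of them contains a set of measure at least $cy$ whose image has diameter less than $r=Cy^{1-t_*-\e}$. Hence $I(r)\geq cy^{2-\xi+\e}$. Since $\e$ is arbitrary, \eqref{eq.algebra} gives $I(r)\geq r^{\tau_\kappa+o(1)}$, and \eqref{eq.pl3} gives $F(s)\geq s^{-\beta+o(1)}$. Together with Step 1, \eqref{eq.sector} and \eqref{eq.ZF}, this proves the first claim.
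\par\medskip

\noindent\textit{Step 3: The phase.}
The function $H(z)=\log F(e^z)$ is holomorphic for $|\operatorname{Im}z|<\pi$ and real on $\R$. We apply Cauchy's theorem on the rectangle $[0,\log W]\times[0,\pi/2]$ and take imaginary parts. By \eqref{eq.sector},
$$\int_1^W\arg F(i\omega)\frac{\dd\omega}\omega=\int_0^{\pi/2}\log\frac{|F(We^{i\theta})|}{|F(e^{i\theta})|}\dd\theta=\frac\pi2\log F(W)+O(1).$$
The right-hand side is $(-\beta\pi/2+o(1))\log W$. Since $\arg(Z(i\omega)-Z_\infty)-\arg F(i\omega)\to0$ by \eqref{eq.ZF}, the second claim follows.\qed

\section{Conclusion and perspectives}\label{sec.concl}

\noindent We have shown that a non-lattice self-similar electrode behaves at high frequency as a resistor in series with a constant phase element, whose exponent is that of Halsey and Leibig. The same formula gives the decay exponent for SLE loops, and it yields Duplantier's value $11/16$ for $\kappa=8/3$.

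Several questions remain. In the lattice case, we bound the oscillations of the phase, but we do not decide whether $P$ is constant. For SLE loops, we obtain the modulus up to a factor $|s|^{o(1)}$, and the phase only on logarithmic average. It is natural to ask whether $s^\beta(Z(s)-Z_\infty)$ converges to a random constant. Finally, Theorem \ref{thm.sle} concerns the continuum model, with the capacitance carried by the external perimeter. The corresponding problem for percolation clusters on a lattice is not addressed here.

\begin{thebibliography}{99}

\bibitem{Aikawa} H. Aikawa, \emph{Boundary Harnack principle and Martin boundary for a uniform domain}, J. Math. Soc. Japan 53 (2001), 119--145.

\bibitem{BBC} R. F. Bass, K. Burdzy and Z.-Q. Chen, \emph{On the Robin problem in fractal domains}, Proc. Lond. Math. Soc. 96 (2008), 273--311.

\bibitem{BDM} E. Bonnetier, C. Dapogny and R. Moskalenko, \emph{Asymptotic expansion of the voltage potential under small Robin perturbations of its boundary conditions}, arXiv:2609.05283.

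\bibitem{Brug} G. J. Brug, A. L. G. van den Eeden, M. Sluyters-Rehbach and J. H. Sluyters, \emph{The analysis of electrode impedances complicated by the presence of a constant phase element}, J. Electroanal. Chem. 176 (1984), 275--295.

\bibitem{Carleson} L. Carleson, \emph{On the support of harmonic measure for sets of Cantor type}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 113--123.

\bibitem{Lungs} G. David, S. Decio, M. Engelstein, M. Filoche, S. Mayboroda and M. Michetti, \emph{Robin Green function estimates and a model of mammalian lungs}, arXiv:2507.13168.

\bibitem{DDEMM} G. David, S. Decio, M. Engelstein, S. Mayboroda and M. Michetti, \emph{Dimension and structure of the Robin harmonic measure on rough domains}, arXiv:2410.23914.

\bibitem{deLevie} R. de Levie, \emph{The influence of surface roughness of solid electrodes on electrochemical measurements}, Electrochim. Acta 10 (1965), 113--130.

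\bibitem{Dup1} B. Duplantier, \emph{Harmonic measure exponents for two-dimensional percolation}, Phys. Rev. Lett. 82 (1999), 3940--3943.

\bibitem{Dup2} B. Duplantier, \emph{Conformal random geometry}, arXiv:math-ph/0608053.

\bibitem{Falconer} K. J. Falconer, \emph{Dimensions and measures of quasi self-similar sets}, Proc. Amer. Math. Soc. 106 (1989), 543--554.

\bibitem{FS} M. Filoche and B. Sapoval, \emph{Can one hear the shape of an electrode? II. Theoretical study of the Laplacian transfer}, Eur. Phys. J. B 9 (1999), 755--763.

\bibitem{GM} J. B. Garnett and D. E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.

\bibitem{GFS} D. S. Grebenkov, M. Filoche and B. Sapoval, \emph{Mathematical basis for a general theory of Laplacian transport towards irregular interfaces}, Phys. Rev. E 73 (2006), 021103.

\bibitem{GMS} E. Gwynne, J. Miller and X. Sun, \emph{Almost sure multifractal spectrum of Schramm--Loewner evolution}, Duke Math. J. 167 (2018), 1099--1237; arXiv:1412.8764.

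\bibitem{HL} T. C. Halsey and M. Leibig, \emph{The double layer impedance at a rough surface: theoretical results}, Ann. Physics 219 (1992), 109--147.

\bibitem{HW} L. I. Hedberg and T. H. Wolff, \emph{Thin sets in nonlinear potential theory}, Ann. Inst. Fourier 33 (1983), 161--187.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{Jones} P. W. Jones, \emph{Quasiconformal mappings and extendability of functions in Sobolev spaces}, Acta Math. 147 (1981), 71--88.

\bibitem{Kim} I. Kim, \emph{Length spectrum in rank one symmetric space is not arithmetic}, Proc. Amer. Math. Soc. 134 (2006), 3691--3696.

\bibitem{LR} G. F. Lawler and M. A. Rezaei, \emph{Minkowski content and natural parameterization for the Schramm--Loewner evolution}, Ann. Probab. 43 (2015), 1082--1120.

\bibitem{LeMehaute} A. Le M\'ehaut\'e and G. Cr\'epy, \emph{Introduction to transfer and motion in fractal media: the geometry of kinetics}, Solid State Ionics 9--10 (1983), 17--30.

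\bibitem{LL} E. H. Lieb and J. L. Lebowitz, \emph{The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei}, Adv. Math. 9 (1972), 316--398.

\bibitem{Liu} S. H. Liu, \emph{Fractal model for the ac response of a rough interface}, Phys. Rev. Lett. 55 (1985), 529--532.

\bibitem{Makarov} N. G. Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. 51 (1985), 369--384.

\bibitem{Nyikos} L. Nyikos and T. Pajkossy, \emph{Fractal dimension and fractional power frequency-dependent impedance of blocking electrodes}, Electrochim. Acta 30 (1985), 1533--1540.

\bibitem{OhWinter} H. Oh and D. Winter, \emph{Prime number theorems and holonomies for hyperbolic rational maps}, Invent. Math. 208 (2017), 401--440.

\bibitem{OW} D. S. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987), 1--141.

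\bibitem{RZ} M. A. Rezaei and D. Zhan, \emph{Higher moments of the natural parameterization for SLE curves}, Ann. Inst. Henri Poincar\'e Probab. Stat. 53 (2017), 182--199.

\bibitem{Sapoval} B. Sapoval, R. Gutfraind, P. Meakin, M. Keddam and H. Takenouti, \emph{Equivalent-circuit, scaling, random-walk simulation, and an experimental study of self-similar fractal electrodes and interfaces}, Phys. Rev. E 48 (1993), 3333--3344.

\bibitem{Sullivan79} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

\bibitem{Sullivan} D. Sullivan, \emph{Conformal dynamical systems}, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983, 725--752.

\bibitem{Werner} W. Werner, \emph{The conformally invariant measure on self-avoiding loops}, J. Amer. Math. Soc. 21 (2008), 137--169.

\bibitem{ZhanHolder} D. Zhan, \emph{Optimal H\"older continuity and dimension properties for SLE with Minkowski content parametrization}, Probab. Theory Related Fields 175 (2019), 447--466; arXiv:1706.05603.

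\bibitem{ZhanLoop} D. Zhan, \emph{SLE loop measures}, Probab. Theory Related Fields 179 (2021), 345--406; arXiv:1702.08026.

\end{thebibliography}

\end{document}
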